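\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{hypA}{Hypothesis $\mathbf{A}_k$}
\newcommand{\C}{\mathbb{C}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\wt}{\widetilde}

\begin{document}
\title[Bi-Lipschitz invariance of weights]{Bi-Lipschitz invariance of the weights of complex semi-quasihomogeneous hypersurface-germs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study whether the metric of an isolated complex quasihomogeneous, or semi-quasihomogeneous, hypersurface singularity determines its weights. We prove that, in any number of variables, two such germs which are bi-Lipschitz homeomorphic for the outer metric have the same normalized weights. In particular, they have the same multiplicity, spectrum and embedded topological type.
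\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Recovering the weights of a quasihomogeneous singularity from its geometry is a classical problem. K. Saito showed in \cite{Sai} that, for an isolated hypersurface singularity, the weights can be normalized to lie in $(0,1/2]$ and are then analytic invariants. They are invariants of the embedded topological type in two variables, by Yoshinaga and Suzuki \cite{YS}, and in three variables, by Saeki \cite{Sae}. In higher dimensions, however, the recent preprint \cite{OAI} presents ambiently homeomorphic quasihomogeneous isolated singularities of multiplicities two and three, hence with different weights. This leaves the question of whether the weights are \textit{bi-Lipschitz invariants}.

The earlier metric results concern particular ratios of weights. Birbrair, Fernandes and Neumann \cite{BFN1} used such ratios to distinguish certain quasihomogeneous surfaces for the inner metric (see also \cite{Fe}). The closest work to ours is that of Kerner and Mendes \cite{KM}. In any dimension, under conditions on a hyperplane section, they construct fast vanishing cycles on perturbations of quasihomogeneous complete intersections. Under further conditions, the vanishing rate of these cycles is the ratio of the two smallest distinct weights. A related question is the metric version of Zariski's multiplicity problem. For ambient bi-Lipschitz homeomorphisms, it was solved in $\C^3$ by Fernandes and Sampaio \cite{FS} and in $\C^4$ by Sampaio \cite{S2}. Further cases, with restrictions on the multiplicity or on the tangent cone, are proved or reviewed in \cite{S2}. To our knowledge, the bi-Lipschitz invariance of the weights was open in four or more variables, even for right equivalence of functions.

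In this paper we prove it in all dimensions, assuming only that the zero sets are bi-Lipschitz homeomorphic. Let us first fix the terminology. A \emph{type} $(w;d)$ consists of rational numbers
\begin{equation}
1=w_1\le w_2\le\dots\le w_n\le d/2,\qquad n\ge2. \label{eq:type}
\end{equation}
The weighted degree of a monomial $x^\alpha$ is $\langle w,\alpha\rangle=\sum w_i\alpha_i$. A holomorphic germ $f\colon(\C^n,0)\to(\C,0)$ is \emph{semi-quasihomogeneous of type} $(w;d)$ if all its monomials have weighted degree at least $d$, and the sum $F$ of its terms of weighted degree $d$ has an isolated critical point. We call $F$ the \emph{principal part} of $f$. The numbers $w_i/d$ are Saito's normalized weights. By \cite{Sai}, every quasihomogeneous polynomial with positive weights and an isolated critical point at $0$ has a type \eqref{eq:type} in suitable analytic coordinates.

We write $V(f)=f^{-1}(0)$. Subsets of $\C^n$ always carry the \emph{outer metric} $|x-y|$. Bi-Lipschitz homeomorphisms between them are not assumed to be subanalytic, nor to extend to homeomorphisms of $\C^n$. Our main result is the following.

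\begin{theorem}\label{thm:main}
Let $f,g\colon(\C^n,0)\to(\C,0)$ be semi-quasihomogeneous of types $(w;d)$ and $(\wt w;\wt d)$. If the germs $(V(f),0)$ and $(V(g),0)$ are bi-Lipschitz homeomorphic, then $w=\wt w$ and $d=\wt d$.
\end{theorem}

In particular, the metric multiplicity problem has a positive answer for pairs of semi-quasihomogeneous germs in every dimension, and the outer metric of such a germ determines its embedded topological type within this class (Corollary \ref{cor:inv}).

The proof is built on the weighted blow-up of C\^amara and Fernandes \cite{CF}, which adapts a construction of Sampaio \cite{S1}. In two variables, they rescale a bi-Lipschitz equivalence according to the weights and obtain in the limit a map relating the \emph{height functions} $F(1,z)$ and $G(1,z)$. There the equality of the weights is known beforehand from topology, and the boundedness needed to pass to the limit, their Hypothesis A, comes from Cauchy's bound on roots. We prove both facts together, one weight at a time. For this we construct chains which lie very close to the hypersurface but cannot be pushed into it (Proposition \ref{prop:thin}), and we show that such a push is possible away from a weighted box (Proposition \ref{prop:push}). Hence the image of one of these chains has to meet the weighted box of the second germ.

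\section{Semi-quasihomogeneous polynomials in $n$ variables}

Let $f$ be semi-quasihomogeneous of type $(w;d)$, with principal part $F$. By finite determinacy we may assume that $f$ is a polynomial. Put $X=V(f)\subset\C^n$.

Let $b$ be the number of indices $i$ with $w_i=w_n$, and let $y\in\C^b$ denote the last $b$ coordinates. Write
\[
d=e\,w_n+\theta,\qquad e\in\mathbb Z,\quad e\ge2,\quad 0\le\theta<w_n .
\]
A homogeneous form is called \emph{non-singular} if it has no critical point other than $0$.

\begin{lemma}\label{lem:alg}
The following statements hold.
\begin{enumerate}
\item If $\theta=0$, then $F(0,y)$ is a non-singular form of degree $e$.
\item If $\theta>0$, let $I=\{i:w_i=\theta\}$. The forms $Q_i(y)=\partial_iF(0,y)$, $i\in I$, of degree $e$, have no common zero other than $0$. The homogeneous part of $f$ of degree $e+1$ is
\[
f_*=\sum_{i\in I}x_iQ_i(y)+(\text{terms involving no }x_i\text{ with }i\in I).
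\]
\item The order of $f$ at $0$ is $\lceil d/w_n\rceil$.
\item For $a$ in a non-empty Zariski open subset of $\C^{n-b}$, the homogeneous part $H_a$ of degree $e$ of $y\mapsto F(a,y)$ is non-singular.
\end{enumerate}
\end{lemma}

\begin{proof}
The polynomials $F(0,y)$ and $\partial_iF(0,y)$ have weighted degrees $d$ and $d-w_i$. Each of them vanishes unless its weighted degree is a multiple of $w_n$. As $\nabla F(0,y)\ne0$ for $y\ne0$, this gives (1) and the first assertion of (2). A monomial of degree $e+1$ containing $x_i$, $i\in I$, has weighted degree at most $d$, with equality only if its other factors are among the $y$. This completes (2). Every monomial of $f$ has degree at least $d/w_n$, so (3) follows from (1) and (2).

If $\theta=0$, then $H_a=F(0,y)$. If $\theta>0$, then $H_a=\sum_{i\in I}a_iQ_i+Q$, where the form $Q$ depends only on the $a_j$ with $w_j<\theta$. Fix these $a_j$. The linear system spanned by $Q$ and the $Q_i$ has no base point, so its general member is non-singular by Bertini's theorem. This proves (4).
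\end{proof}

\noindent\textbf{Choice of coordinates.} The coefficient $\ell=\partial_n^eF/e!$ of $x_n^e$ in $F$ is quasihomogeneous of weighted degree $\theta$. If $\theta=0$, a linear change of $y$ gives $\ell=1$. If $\theta>0$, then $Q_\iota(0,\dots,0,1)\neq0$ for some $\iota\in I$. So $\ell$ contains the monomial $x_\iota$ and may replace it as a coordinate. Both changes preserve weighted degrees. From now on,
\begin{equation}
\ell=1,\qquad\text{or}\qquad \ell=x_\iota\ \text{ with }\ w_\iota<w_n. \label{eq:ell}
\end{equation}

\noindent\textbf{Weighted rescaling.} For $r>0$ put
\[
\delta_r(x)=(r^{w_1}x_1,\dots,r^{w_n}x_n),\qquad \rho(x)=\max_i|x_i|^{1/w_i},
\]
so that $\rho(\delta_rx)=r\rho(x)$. Let $f_r=r^{-d}f\circ\delta_r$ and $X_r=V(f_r)=\delta_r^{-1}X$. As $r\to0$, the coefficients of $f_r$ tend to those of $f_0:=F$. Hence there are $c_0,s_0\in(0,1)$ such that $|\nabla f_s|\ge c_0$ on $\{\rho=1\}$ for $0\le s\le s_0$. By rescaling,
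\begin{equation}
\sum_{i=1}^n\rho(x)^{w_i}|\partial_if_r(x)|\ge c_0\,\rho(x)^d\qquad\text{if } r\ge0 \text{ and } r\rho(x)\le s_0. \label{eq:basic}
\end{equation}

\noindent\textbf{Cuts and height functions.} An index $k\in\{1,\dots,n-1\}$ is a \emph{cut} if $w_k<w_{k+1}$. Given a cut $k$, we write $x=(x',x'')\in\C^k\times\C^{n-k}$. We use the same notation for $k=0$, with $w_0=0$ and no condition on $x'$.

More generally, for a non-empty proper subset $S\subset\{1,\dots,n\}$, write $x=(a,z)$ with $a=(x_i)_{i\in S}$. Following \cite{CF}, we call $F_a(z)=F(a,z)$ a \emph{height function} of $F$.

\smallskip
\noindent\textbf{Notation.} We write $A\lesssim B$ if $A\le CB$ for a constant $C$, and $A\approx B$ if $A\lesssim B\lesssim A$. A property holds for \emph{generic} $a$ if it holds on a dense open semialgebraic set. If it holds for generic $(a,c)$, then for generic $a$ it holds for generic $c$. Chains and homology are singular, with rational coefficients, and $|\sigma|$ is the support of a chain $\sigma$.

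\section{On the gradient of height functions}

The restriction of $F$ to a coordinate subspace may have non-isolated critical points, as for $x_1^{15}+x_1x_2^7+x_3^5$ on $\{x_1=0\}$. We show here that generic height functions nevertheless behave well at infinity.

We use Puiseux's theorem with parameters \cite{Pa} in the following form. \emph{Let $u(a,r)$ be a real semialgebraic function on $\Omega\times(0,r_1)$, with $\Omega\subset\mathbb R^m$ open and semialgebraic. For generic $a_0\in\Omega$, near $(a_0,0)$, either $u=0$ or $u=r^qv(a,r^{1/p})$, where $q\in\mathbb Q$, $p$ is a positive integer, and $v$ is real analytic with $v(a_0,0)\ne0$.} In particular, $|\nabla_au|\lesssim|u|$ near $(a_0,0)$, and a bounded $u$ extends continuously to $r=0$ there.

The next lemma is a variant of the familiar fact that Verdier-type conditions hold generically.

\begin{lemma}\label{lem:generic}
Let $S\subset\{1,\dots,n\}$ be non-empty and proper. For generic $a_0\in\C^S$ there are a neighborhood $D$ of $a_0$ and $C,r_0>0$ such that
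\begin{equation}
\sum_{i\in S}|\partial_if_r(a,z)|\le C\Big(|f_r(a,z)|+\sum_{j\notin S}|z_j\,\partial_jf_r(a,z)|\Big) \label{eq:generic}
\end{equation}
for all $a\in D$, all $z$ and all $0\le r\le r_0$.
\end{lemma}

\begin{proof}
By continuity it suffices to treat $r>0$. Let $A$ be the left-hand side of \eqref{eq:generic} and $B$ the expression in parentheses. Let $m(a,r)\in[0,1]$ be the supremum over $z$ of $A/(A+B)$, where $0/0$ is read as $0$. This function is semialgebraic, so it extends continuously to $r=0$ near a generic $a_0$. The conclusion holds at such a point if $m(a_0,0)<1$.

It remains to exclude that $m(a,0)=1$ on an open ball $\Omega$. In that case choose a semialgebraic map $z(a,r)$ along which $A/(A+B)>m(a,r)-r$, and put $u(a,r)=f_r(a,z(a,r))$. Apply Puiseux's theorem to the real and imaginary parts of $u$ and of the $z_j$. At a fixed generic $a\in\Omega$ we get $|\nabla_au|\lesssim|u|$ and $|\nabla_az_j|\lesssim|z_j|$ as $r\to0$. For $i\in S$, the chain rule gives
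\[
\partial_if_r=\frac{\partial u}{\partial\operatorname{Re}a_i}-\sum_{j\notin S}\partial_jf_r\,\frac{\partial z_j}{\partial\operatorname{Re}a_i}.
\]
Thus $A\lesssim B$ at $(a,z(a,r))$ as $r\to0$. This contradicts $A/(A+B)\to1$.
\end{proof}

\begin{corollary}\label{cor:proper}
Suppose that $w_S:=\max_{i\in S}w_i<w_n$. For generic $a\in\C^S$, the polynomial map $\nabla F_a$ is proper. Hence it is surjective and has finite fibers.
\end{corollary}

\begin{proof}
Fix a generic $a$. We first observe that
\begin{equation}
|F_a(z)|\lesssim1+\sum_j|z_j\,\partial_jF_a(z)|. \label{eq:BL}
\end{equation}
Otherwise, by curve selection, the quotient of the two sides tends to infinity along a Puiseux arc $z(\tau)$, $\tau\to0^+$. Then $F_a(z(\tau))$ has negative order in $\tau$, so
\[
|F_a(z(\tau))|\approx\Big|\tau\frac{d}{d\tau}F_a(z(\tau))\Big|\le\sum_j|\tau\dot z_j|\,|\partial_jF_a|\lesssim\sum_j|z_j\,\partial_jF_a|,
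\]
a contradiction. Now \eqref{eq:basic} and \eqref{eq:generic} with $r=0$, together with \eqref{eq:BL}, give
\[
\rho^d\lesssim\rho^{w_S}\big(1+\rho^{w_n}|\nabla F_a(z)|\big)\qquad\text{for }\rho=\rho(a,z)\ge1 .
\]
Since $d\ge2w_n>w_S+w_n$, it follows that $|\nabla F_a(z)|\to\infty$ as $z\to\infty$.
\end{proof}

In particular, these height functions are tame in the sense of Broughton \cite{Br}.

\begin{corollary}\label{cor:vertical}
Let $k$ be $0$ or a cut. For generic $a_0\in\C^k$ there are a ball $D_0$ centered at $a_0$ and $r_0>0$ such that
\begin{equation}
\rho(x)^{d-w_k}+\sum_{i\le k}|\partial_if_r(x)|\lesssim\sum_{j>k}\rho(x)^{w_j}|\partial_jf_r(x)|, \label{eq:vertical}
\end{equation}
uniformly for $0<r\le r_0$ and $x\in X_r$ with $x'\in D_0$ and $r\rho(x)\le s_0$. If $k>0$, we may take $0\notin\overline{D_0}$.
\end{corollary}

\begin{proof}
For $k=0$ this is \eqref{eq:basic}. For $k>0$, apply Lemma \ref{lem:generic} with $S=\{1,\dots,k\}$ and $a_0\ne0$. Since $f_r(x)=0$, it bounds the sum on the left. If $0\notin\overline{D_0}$, then $\rho(x)$ is bounded away from zero. So $1\lesssim\rho^{w_k}$ and $\rho^{w_i}\lesssim\rho^{w_k}$ for $i\le k$, and \eqref{eq:basic} bounds $\rho^{d-w_k}$.
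\end{proof}

\section{Thin chains and retractions}

For the cusp $x_2^2=x_1^3$, consider the segment joining the two points over $x_1=r$. It lies within $r^{3/2}$ of the curve, but its ends cannot be joined inside the curve without travelling a distance comparable to $r$. The next proposition provides chains of this kind at every cut. Their boundaries are akin to the fast cycles of \cite{KM}. What we need in addition is the estimate in (T2), whose exponent is the \emph{largest} weight.

\begin{proposition}\label{prop:thin}
Let $k$ be a cut and $N=n-k$. For generic $a_0\in\C^k$, zero is a regular value of $F_{a_0}$, and there are a neighborhood $D$ of $a_0$, a closed ball $B\subset\C^N$ and $M,\eta,r_0>0$ with the following property. For all $a\in D$ and $0<r\le r_0$ there is an $N$-chain $\sigma$ in $\C^n$ such that:
\begin{enumerate}
\item[(T1)] $|\sigma|\subset\delta_r(\{a\}\times B)$;
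\item[(T2)] $|\partial\sigma|\subset X$, and $\dist(x,X)\le Mr^{w_n}$ for all $x\in|\sigma|$;
\item[(T3)] $\partial\sigma$ is not a boundary in $\{x\in X:\dist(x,|\sigma|)<\eta\, r^{w_k}\}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $h=F_{a_0}$ and $\lambda(z)=\ell(a_0,z)$. By Sard's theorem for the projection $V(F)\setminus\{0\}\to\C^k$, zero is a regular value of $h$. By Corollary \ref{cor:proper}, $\nabla h$ is proper. By \eqref{eq:ell}, $\lambda$ is either a non-zero constant or a coordinate $x_\iota$ with $\iota>k$ and $w_\iota<w_n$. The chain will be a thimble of the pencil $h=\xi\lambda$, $\xi\in\C$.

\smallskip
\noindent\textbf{Claim 1.} The set $\Sigma=\{(z,\xi):(h-\xi\lambda)(z)=0,\ \nabla(h-\xi\lambda)(z)=0\}$ is finite and non-empty.

If $\lambda$ is constant, $\Sigma$ is in bijection with the critical set of $h$, and Corollary \ref{cor:proper} applies. Suppose that $\lambda=x_\iota$. Let
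\[
\Gamma=\{z:\partial_jh(z)=0\text{ for all }j\ne\iota\},\qquad \xi=\partial_\iota h|_\Gamma,\qquad c=(h-\xi\lambda)|_\Gamma .
\]
Since $\nabla h$ is proper, $\Gamma$ is an algebraic curve of pure dimension one and $\xi\colon\Gamma\to\C$ is proper. The points of $\Sigma$ correspond to the zeros of $c$. Every irreducible component of $\Gamma$ contains a zero of $\xi$. This is a critical point of $h$, so $c=h\ne0$ there. Thus $c$ has finitely many zeros.

Apply Corollary \ref{cor:proper} to $S=\{1,\dots,k,\iota\}$. As $a_0$ is generic, the restriction of $h$ to a generic hyperplane $x_\iota=\mathrm{const}$ has a critical point. Hence $\lambda$ does not vanish identically on $\Gamma$.

Suppose that $c$ has no zero, so that $\lambda/c$ is holomorphic on $\Gamma$. On $\Gamma$ we have $dh=\xi\,d\lambda$, and therefore $dc=-\lambda\,d\xi$. On each branch of $\Gamma$ at infinity, $c$ is a meromorphic Puiseux series in $1/\xi$, so
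\[
\frac{\lambda}{c}=-\frac1c\,\frac{dc}{d\xi}=O(1/|\xi|)\longrightarrow0 .
\]
By the maximum principle, $\lambda=0$ on $\Gamma$. This contradiction proves Claim 1.

\smallskip
Fix $\Lambda>0$ such that $|\xi|<\Lambda$ on $\Sigma$.

\smallskip
\noindent\textbf{Claim 2.} For all large $R$ and all $|\xi|\le\Lambda$, the hypersurface $h=\xi\lambda$ is non-singular along the sphere $|z|=R$ and transverse to it.

Otherwise there is a Puiseux arc $(z(\tau),\xi(\tau))$, $\tau\to0^+$, with $|z|\to\infty$ and $|\xi|\le\Lambda$, on which $h=\xi\lambda$ and $\nabla(h-\xi\lambda)=\kappa\bar z$ for some $\kappa(\tau)\in\C$. Differentiating the first equation gives $\kappa\sum\bar z_j\dot z_j=\lambda\dot\xi$. Now $|\tau\sum\bar z_j\dot z_j|\approx|z|^2$, $|\tau\dot\xi|\lesssim1$ and $|\lambda|\lesssim|z|$. So $|\kappa z|$ is bounded, and then so is $\nabla h$. This contradicts properness and proves Claim 2.

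\smallskip
Fix such an $R$, with $|z|<R$ on $\Sigma$, and let $B=\{|z|\le R\}$. For $(a,r)$ close to $(a_0,0)$ and $|\xi|\le\Lambda$, set
\[
W_\xi=\{z\in B: f_r(a,z)=\xi\,\partial_n^ef_r(a,z)/e!\}.
\]
These equations are small perturbations of $h=\xi\lambda$. Hence all the $W_\xi$ are non-singular along $\partial B$ and transverse to it, and $W_0$ is non-singular. The set $\Sigma$ is given by $N+1$ equations in $N+1$ unknowns, and isolated solutions of such a system persist. So the perturbed system has solutions in $B\times\{|\xi|\le\Lambda\}$. None of them lies on the boundary, so they are finite in number. Let $\xi_1\neq0$ be a value of least modulus occurring among them, and put
\[
E=\{(z,\xi):\xi\in[0,\xi_1],\ z\in W_\xi\}.
\]

This family is a smoothing of $W_{\xi_1}$, which has only isolated hypersurface singularities, and it is trivial outside Milnor balls around them. By the usual description of such a smoothing (see \cite{Lo}), $E$ is homotopy equivalent to $W_{\xi_1}$, and $H_N(E,W_0)$ is the sum of the reduced groups $\wt H_{N-1}$ of the Milnor fibers. In particular, $H_N(E,W_0)\ne0$. On the other hand, $W_{\xi_1}$ is homotopy equivalent to $W_{\xi_1}\setminus\partial B$. This is a Stein space of dimension $N-1$, so it has no homology above degree $N-1$ \cite{Ha}. Thus $H_N(E)=0$, and $H_N(E,W_0)\to H_{N-1}(W_0)$ is injective.

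Take a relative cycle with non-zero class in $H_N(E,W_0)$ and project it to $\{a\}\times B$. We get a chain $\sigma_0$ whose boundary is non-zero in $H_{N-1}(W_0)$, where $W_0$ is identified with $X_r\cap(\{a\}\times B)$. Let $\sigma=\delta_r\sigma_0$. Then (T1) holds and $|\partial\sigma|\subset X$.

At a point $x\in|\sigma_0|$ we have $|f_r|\le\Lambda|\partial_n^ef_r|/e!$. Consider the polynomial $\zeta\mapsto f_r(x_1,\dots,x_{n-1},x_n+\zeta)$. If it does not vanish at $0$, then the $e$-th elementary symmetric function of the reciprocals of its roots has modulus at least $1/\Lambda$. So in all cases it has a root with $|\zeta|\le M:=(2^{\deg f}\Lambda)^{1/e}$. Applying $\delta_r$, we obtain (T2).

\smallskip
\noindent\textbf{Claim 3.} There is $\eta>0$ such that, for $(a,r)$ close to $(a_0,0)$, the cycle $\partial\sigma_0$ is not a boundary in $Z=\{x\in X_r:|x'-a|<\eta,\ r\rho(x)<\eta\}$.

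On the part of $X_r$ where \eqref{eq:vertical} holds, lift a vector $v\in\C^k$, $|v|\le1$, to the vector field whose remaining components are
\[
v_j=-\Big(\sum_{i\le k}v_i\,\partial_if_r\Big)\frac{\rho^{2w_j}\,\overline{\partial_jf_r}}{\sum_{l>k}\rho^{2w_l}|\partial_lf_r|^2},\qquad j>k.
\]
This field is locally Lipschitz and tangent to $X_r$. By \eqref{eq:vertical}, and because $\rho$ is bounded away from zero, $|v_j|\lesssim\rho^{w_j}$ for all $j$. So in unit time its flow multiplies $\rho$ by at most a constant $K_1$, independent of $r$.

Take $\eta$ smaller than $1$, than $s_0/K_1$ and than half the radius of $D_0$. Starting at $x\in Z$, follow the lift of $v=a-x'$ for unit time. This defines a continuous map from $Z$ to
\[
W=\{x\in X_r:x'=a,\ r\rho(x)<s_0\}.
\]
For small $r$ we have $W_0\subset Z$, and the map is the identity on $W_0$.

By \eqref{eq:vertical}, $W$ is a closed complex submanifold, of dimension $N-1$, of an open polydisc containing $B$. Let $\chi\ge0$ be a smooth convex exhaustion function of this polydisc which vanishes near $B$. Then $|z|^2+\chi$ is a strictly plurisubharmonic exhaustion of $W$, and $W_0$ is a regular sublevel set. By the Morse-theoretic argument of Andreotti and Frankel \cite{AF}, $W$ is obtained up to homotopy from $W_0$ by attaching cells of dimension at most $N-1$. Therefore $H_{N-1}(W_0)\to H_{N-1}(W)$ is injective, and Claim 3 follows.

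\smallskip
Finally, for small $r$ the set in (T3) is contained in $\delta_r(Z)$. So (T3) holds.
\end{proof}

In the opposite direction, points which are far outside the weighted box $\{\rho\le r\}$ and within $O(r^{w_n})$ of $X$ can be pushed into $X$. We state this in rescaled coordinates.

\begin{proposition}\label{prop:push}
Let $k$ be $0$ or a cut, let $a_0$ be as in Corollary \ref{cor:vertical}, and let $M>0$. There are a neighborhood $D$ of $a_0$ and $C,K,r_0>0$ with the following property. For $0<r\le r_0$, let $T_r$ be the set of $x\in\C^n$ such that
\[
x'\in D,\quad \rho(x)\ge K,\quad r\rho(x)\le\min\{r^{w_k/w_n},s_0/2\},\quad \dist(\delta_rx,X)\le Mr^{w_n}.
\]
Then there is a continuous map $\pi_r\colon T_r\to X_r$ which is the identity on $T_r\cap X_r$, preserves $x'$, and satisfies
\begin{equation}
|\pi_r(x)_j-x_j|\le C\rho(x)^{w_j-w_n}\qquad\text{for }j>k. \label{eq:move}
\end{equation}
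\end{proposition}

\begin{proof}
Let $D$ be the ball concentric with $D_0$ of half the radius. The implied constants below do not depend on $x$, $r$ or $K$, provided $K$ is large and $r_0$ is small.

Let $x\in T_r$, and put $t=1/\rho(x)$ and $s=r\rho(x)$. Then $r=st$, $t\le1/K$ and $s\le s_0/2$. The condition $s^{w_n}\le r^{w_k}$ reads $r^{w_n-w_k}\le t^{w_n}$. Choose $p\in X_r$ with $|x_i-p_i|\le Mr^{w_n-w_i}$ for all $i$, and put $\hat x=\delta_tx$, $\hat p=\delta_tp$. Then $\rho(\hat x)=1$, $f_s(\hat p)=0$, and
\begin{equation}
\begin{aligned}
|\hat x_j-\hat p_j|&\le Ms^{w_n-w_j}t^{w_n}\le Mt^{w_n}&&\text{for all }j,\\
|\hat x_i-\hat p_i|&\le Mr^{w_n-w_k}t^{w_i}\le Mt^{w_n+w_i}&&\text{for }i\le k.
\end{aligned}\label{eq:close}
\end{equation}
In particular, $1/2\le\rho(\hat p)\le2$ and $p'\in D_0$, so \eqref{eq:vertical} holds at $p$.

Let $\nabla''$ denote the gradient with respect to $x''$, and let $\gamma=|\nabla''f_s(\hat p)|$. Since $\partial_if_r(p)=t^{w_i-d}\partial_if_s(\hat p)$, inequality \eqref{eq:vertical} becomes
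\[
t^{w_k}+\sum_{i\le k}t^{w_i}|\partial_if_s(\hat p)|\lesssim\gamma .
\]
The second derivatives of $f_s$ are bounded on compact sets, uniformly in $s$. Moreover, $t^{w_n}/t^{w_k}$ is as small as we wish when $K$ is large. Taylor's formula and \eqref{eq:close} therefore give
\[
|f_s(\hat x)|\lesssim\gamma t^{w_n}+t^{2w_n}\lesssim\gamma t^{w_n},\qquad |\nabla''f_s(\hat x)|\ge\gamma/2 .
\]

Let $\mathbf n\in\{0\}\times\C^{n-k}$ be the unit vector in the direction of $\overline{\nabla''f_s(\hat x)}$, and let $u_x(\zeta)=f_s(\hat x+\zeta\mathbf n)$. This polynomial depends continuously on $x$, and not on the choice of $p$. We have shown that
\[
t^{w_k}\lesssim|u_x'(0)|,\qquad |u_x(0)|\le C_1t^{w_n}|u_x'(0)|
\]
for a constant $C_1$. On the circle $|\zeta|=2C_1t^{w_n}$, for large $K$,
\[
|u_x(\zeta)-u_x'(0)\zeta|\le C_1t^{w_n}|u_x'(0)|+O(t^{2w_n})<|u_x'(0)\zeta| .
\]
By Rouch\'e's theorem, $u_x$ has exactly one zero $\zeta(x)$ inside this circle. It depends continuously on $x$, and it is $0$ if $x\in X_r$. The map $\pi_r(x)=\delta_t^{-1}(\hat x+\zeta(x)\mathbf n)$ has the required properties, with $C=2C_1$.
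\end{proof}

\noindent\textbf{Generic sets.} For each cut $k$, fix a dense open semialgebraic set $U_k\subset\C^k\setminus\{0\}$ of points at which Corollary \ref{cor:vertical} and Proposition \ref{prop:thin} hold. For $k=n-b$ we also require $H_a$ to be non-singular on $U_k$. Let $U_0=\C^0$. Shrinking these sets by descending induction, we arrange the following, where $k$ is $0$ or a cut and $m$ is the next cut:
\begin{equation}
\text{for every }a\in U_k,\text{ the set }\{c\in\C^{m-k}:(a,c)\in U_m\}\text{ is dense.} \label{eq:dense}
\end{equation}

\section{Weighted blow-up of a bi-Lipschitz homeomorphism}

From now on, $f$ and $g$ are as in Theorem \ref{thm:main}, both prepared as in Section 2, and $Y=V(g)$. The objects attached to $g$ carry a tilde. Let $\varphi\colon(X,0)\to(Y,0)$ be an $L$-bi-Lipschitz homeomorphism. By McShane's extension theorem, there is a Lipschitz map $\Phi\colon\C^n\to\C^n$ which agrees with $\varphi$ on $X$ near $0$. It need not be injective.

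Let $p_\nu\in X$ tend to $0$, and let $t_\nu\to0^+$. The maps
\[
v\longmapsto\frac{\Phi(p_\nu+t_\nu v)-\Phi(p_\nu)}{t_\nu}
\]
fix $0$ and are uniformly Lipschitz. By the Arzel\`a--Ascoli theorem, a subsequence converges locally uniformly to a Lipschitz map $\psi\colon\C^n\to\C^n$. We pass to this subsequence and call $\psi$ a \emph{blow-up of $\Phi$ along $p_\nu$ at the scale $t_\nu$}. For $p_\nu=0$ this is the construction of \cite{S1}. The weighted blow-up of \cite{CF} corresponds to $n=2$, $p_\nu=\delta_{r_\nu}(1,z_0)$ and $t_\nu=r_\nu^{w_2}$.

\begin{lemma}\label{lem:limit}
Suppose that, after multiplication by non-zero constants depending on $\nu$, the polynomials $f(p_\nu+t_\nu v)$ and $g(\varphi(p_\nu)+t_\nu v)$ converge to non-zero polynomials $P(v)$ and $\wt P(v)$. Then $\psi$ restricts to a bi-Lipschitz homeomorphism from $V(P)$ onto $V(\wt P)$.
\end{lemma}

\begin{proof}
By Hurwitz's theorem, each $v\in V(P)$ is the limit of a sequence $v_\nu$ with $p_\nu+t_\nu v_\nu\in X$. Conversely, every accumulation point of such a sequence lies in $V(P)$. The same holds for $Y$. Hence $\psi(V(P))\subset V(\wt P)$, and the bi-Lipschitz inequalities pass to the limit. Given $\wt v\in V(\wt P)$, take $\wt v_\nu\to\wt v$ with $\varphi(p_\nu)+t_\nu\wt v_\nu\in Y$. The preimages of these points have the form $p_\nu+t_\nu v_\nu$ with $v_\nu$ bounded. Any accumulation point $v$ of the $v_\nu$ satisfies $\psi(v)=\wt v$.
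\end{proof}

This proof applies to arbitrary polynomials $f$ and $g$. For constant $p_\nu$ it is Sampaio's proof that bi-Lipschitz homeomorphic germs have bi-Lipschitz homeomorphic tangent cones \cite{S1}.

To compute the limits, both $p_\nu$ and $\varphi(p_\nu)$ must stay in weighted boxes of comparable size. The following condition takes the place of Hypothesis A of \cite{CF}.

\begin{hypA}
The index $k$ is $0$ or a cut of both $w$ and $\wt w$, and $w_i=\wt w_i$ for $i\le k$. Moreover, there are $r_\nu\to0^+$ and $p_\nu\in X$ such that
\[
\delta_{r_\nu}^{-1}(p_\nu)\longrightarrow\mathbf p\in U_k\times\C^{n-k},\qquad
\wt\delta_{r_\nu}^{-1}(\varphi(p_\nu))\longrightarrow\wt{\mathbf p}\in\wt U_k\times\C^{n-k}.
\]
\end{hypA}

This hypothesis is symmetric in $X$ and $Y$. For $k=0$ it holds with $p_\nu=0$.

\section{Weights and bi-Lipschitz equivalence}

The goal of this section is the following proposition.

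\begin{proposition}\label{prop:weights}
We have $w=\wt w$, and Hypothesis $\mathrm A_{n-b}$ holds.
\end{proposition}

Here is an instance in which an intermediate weight is what separates the germs.

\begin{example}
Consider the hypersurfaces $x_1^{23}+x_2^{19}+x_3^c+x_4^2=0$, where $c\in\{3,5,7,11,13,17\}$. By Brieskorn's criterion \cite{Bri}, they are all topological manifolds. They have the same multiplicity, the same tangent cone and the same weights $w_1,w_2,w_4$. Since $w_3=23/c$, no two of them are bi-Lipschitz homeomorphic as germs at $0$.
\end{example}

Let $m$ be a cut of $w$, let $r_\nu\to0^+$, and let $a_\nu\to a\in U_m$. For large $\nu$, Proposition \ref{prop:thin} gives chains $\sigma_\nu$ for the parameters $(a_\nu,r_\nu)$, with $B$, $M$ and $\eta$ independent of $\nu$. We call them \emph{thin chains at the cut $m$ over $a_\nu$}.

\begin{lemma}\label{lem:nopush}
There is no subsequence along which one can find continuous maps $\Pi_\nu\colon\Phi(|\sigma_\nu|)\to Y$ that fix $\Phi(|\sigma_\nu|)\cap Y$ pointwise and move points by $o(r_\nu^{w_m})$, uniformly.
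\end{lemma}

\begin{proof}
Given such maps, $\Theta_\nu=\varphi^{-1}\circ\Pi_\nu\circ\Phi$ sends $|\sigma_\nu|$ into $X$ and fixes $|\partial\sigma_\nu|$ pointwise. For $x\in|\sigma_\nu|$, let $q\in X$ be a nearest point. By (T2), $|x-q|=O(r_\nu^{w_n})=o(r_\nu^{w_m})$. Therefore
\[
|\Theta_\nu(x)-q|\le L\,|\Pi_\nu(\Phi(x))-\Phi(q)|=o(r_\nu^{w_m}).
\]
The chain $\Theta_\nu\sigma_\nu$ lies in $X$, within $o(r_\nu^{w_m})$ of $|\sigma_\nu|$, and has boundary $\partial\sigma_\nu$. This contradicts (T3).
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:weights}]
We begin with the largest weight.

\smallskip
\noindent\textbf{Claim 1.} $w_n=\wt w_n$.

By symmetry, suppose that $w_n>\wt w_n$. Then $w_n>1$, so $w$ has a first cut $m$, and $w_m=1$. Take any sequence $r_\nu\to0^+$, and thin chains $\sigma_\nu$ at this cut over a fixed $a\in U_m$. Since $a\ne0$, we have $|x|\approx r_\nu$ on $|\sigma_\nu|$. By (T2) and the bi-Lipschitz property of $\varphi$,
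\[
|\Phi(x)|\approx r_\nu,\qquad\dist(\Phi(x),Y)\lesssim r_\nu^{w_n}=t_\nu^{\wt w_n}\qquad\text{for }x\in|\sigma_\nu|,
\]
where $t_\nu=r_\nu^{w_n/\wt w_n}=o(r_\nu)$. Near the origin, $|\cdot|\lesssim\wt\rho$. So on $\Phi(|\sigma_\nu|)$ we have $\wt\rho\to0$ and $\wt\rho/t_\nu\to\infty$, uniformly.

Thus Proposition \ref{prop:push} for $Y$, with $k=0$ and $r=t_\nu$, applies to $\wt\delta_{t_\nu}^{-1}\Phi(|\sigma_\nu|)$. By \eqref{eq:move}, the map $\wt\delta_{t_\nu}\circ\wt\pi_{t_\nu}\circ\wt\delta_{t_\nu}^{-1}$ moves points by $O(t_\nu)=o(r_\nu)$. This contradicts Lemma \ref{lem:nopush} and proves Claim 1.

\smallskip
Now assume Hypothesis $\mathrm A_k$, and put
\[
\beta=\min\{w_{k+1},\wt w_{k+1}\}>w_k .
\]
If $\beta=w_n$, then all the remaining weights of both germs equal $w_n$. So $w=\wt w$ and $k=n-b$, as required. Since $\mathrm A_0$ holds, it is enough to show that if $\beta<w_n$, then $\mathrm A_m$ holds for some $m>k$.

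Let $m$ and $\wt m$ be the numbers of indices $i$ with $w_i\le\beta$ and $\wt w_i\le\beta$, respectively. By symmetry we may assume that $m\ge\wt m$. Then $m>k$, the index $m$ is the next cut of $w$ after $k$, and $w_{k+1}=\dots=w_m=\beta$. Identify $\C^m$ with $\C^m\times\{0\}\subset\C^n$, and for $v\in\C^m$ put
\[
a(v)=(\mathbf p_1,\dots,\mathbf p_k,\ \mathbf p_{k+1}+v_{k+1},\dots,\mathbf p_m+v_m).
\]
By \eqref{eq:dense}, the open set $\Omega=\{v\in\C^m:a(v)\in U_m\}$ is dense.

\smallskip
\noindent\textbf{Claim 2.} For each $v\in\Omega$ there are points $q_\nu\in X$ such that
\[
q_\nu=p_\nu+r_\nu^\beta v+o(r_\nu^\beta),
\]
and the sequences $\delta_{r_\nu}^{-1}(q_\nu)$ and $\wt\delta_{r_\nu}^{-1}(\varphi(q_\nu))$ are bounded.

Let $a_\nu$ consist of the first $m$ coordinates of $\delta_{r_\nu}^{-1}(p_\nu+r_\nu^\beta v)$. Then $a_\nu\to a(v)$. Take thin chains $\sigma_\nu$ at the cut $m$ over $a_\nu$. By (T1),
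\begin{equation}
x=p_\nu+r_\nu^\beta v+O(r_\nu^{w_{m+1}})\qquad\text{for }x\in|\sigma_\nu|. \label{eq:location}
\end{equation}
Let $\kappa_\nu$ be the minimum of $\wt\rho/r_\nu$ on $\Phi(|\sigma_\nu|)$. Suppose that $\kappa_\nu\to\infty$ along a subsequence. We check the remaining conditions of Proposition \ref{prop:push} for $Y$, at the index $k$, with $a_0=(\wt{\mathbf p}_1,\dots,\wt{\mathbf p}_k)$.

By \eqref{eq:location}, the set $\Phi(|\sigma_\nu|)$ lies within $O(r_\nu^\beta)$ of $\varphi(p_\nu)$. Since $\beta>w_k$, the first $k$ coordinates on $\wt\delta_{r_\nu}^{-1}\Phi(|\sigma_\nu|)$ tend uniformly to $a_0$. On $\Phi(|\sigma_\nu|)$, the $i$-th coordinate is $O(r_\nu^{w_i})$ for $i\le k$ and $O(r_\nu^\beta)$ for $i>k$. Hence
\[
\wt\rho\lesssim r_\nu^{\beta/w_n}=o(r_\nu^{w_k/w_n})\qquad\text{on }\Phi(|\sigma_\nu|).
\]
Finally, by (T2) and Claim 1, this set lies within $O(r_\nu^{\wt w_n})$ of $Y$.

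So $\Pi_\nu=\wt\delta_{r_\nu}\circ\wt\pi_{r_\nu}\circ\wt\delta_{r_\nu}^{-1}$ is defined on $\Phi(|\sigma_\nu|)$. It preserves the first $k$ coordinates. For $j>k$, it changes the $j$-th coordinate by at most
\[
C\,r_\nu^{\wt w_j}\,\kappa_\nu^{\wt w_j-w_n}.
\]
This is $o(r_\nu^\beta)$ if $\wt w_j>\beta$. It is also $o(r_\nu^\beta)$ if $\wt w_j=\beta$, because $\beta<w_n$ and $\kappa_\nu\to\infty$. As $\beta=w_m$, this contradicts Lemma \ref{lem:nopush}.

Therefore $\kappa_\nu$ is bounded. Choose $x_\nu\in|\sigma_\nu|$ with $\wt\rho(\Phi(x_\nu))=\kappa_\nu r_\nu$, and let $q_\nu\in X$ be a point nearest to $x_\nu$. Both $|q_\nu-x_\nu|$ and $|\varphi(q_\nu)-\Phi(x_\nu)|$ are $O(r_\nu^{w_n})$, so these differences stay bounded after either rescaling. Together with (T1) and \eqref{eq:location}, this proves Claim 2.

\smallskip
\noindent\textbf{Claim 3.} $\wt m=m$, and Hypothesis $\mathrm A_m$ holds.

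Let $\psi$ be a blow-up of $\Phi$ along $p_\nu$ at the scale $r_\nu^\beta$. For $v\in\Omega$ and $q_\nu$ as in Claim 2,
\begin{equation}
\psi(v)=\lim_{\nu\to\infty}\frac{\varphi(q_\nu)-\varphi(p_\nu)}{r_\nu^\beta}. \label{eq:psi}
\end{equation}
The $j$-th coordinate of the numerator is $O(r_\nu^{\wt w_j})$, so $\psi(v)\in\C^{\wt m}\times\{0\}$. Formula \eqref{eq:psi} also gives $|\psi(u)-\psi(v)|\ge|u-v|/L$ for $u,v\in\Omega$. By density, $\psi$ restricts to a continuous injection $\C^m\to\C^{\wt m}$. Since $m\ge\wt m$, invariance of domain shows that $m=\wt m$ and that this restriction is open. In particular, $m$ is a cut of $\wt w$, and $w_i=\wt w_i$ for $i\le m$.

Define $\wt a(v)$ and the dense open set $\wt\Omega\subset\C^m$ as above, using $\wt{\mathbf p}$ and $\wt U_m$. As $\psi(\Omega)$ is open, there is $v\in\Omega$ with $\psi(v)\in\wt\Omega$. For this $v$, the first $m$ coordinates of $\delta_{r_\nu}^{-1}(q_\nu)$ tend to $a(v)\in U_m$. By \eqref{eq:psi}, those of $\wt\delta_{r_\nu}^{-1}(\varphi(q_\nu))$ tend to $\wt a(\psi(v))\in\wt U_m$. The other coordinates are bounded. So a subsequence of $(r_\nu,q_\nu)$ satisfies Hypothesis $\mathrm A_m$. This proves Claim 3 and the proposition.
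\end{proof}

\section{Height functions and the weighted degree}

It remains to recover $d=ew_n+\theta$. We use the Lipschitz regularity theorem \cite[Thm. 4.2]{S1}: \emph{a complex analytic set which is bi-Lipschitz homeomorphic near a point to a Euclidean ball is smooth at that point.} Hence bi-Lipschitz homeomorphisms between reduced complex analytic sets preserve their singular loci.

\begin{lemma}\label{lem:cones}
Let $k\ge0$ and $b\ge2$. Let $Q$ and $\wt Q$ be non-singular forms on $\C^b$ of degrees at least $2$. If $\C^k\times V(Q)$ and $\C^k\times V(\wt Q)$ are bi-Lipschitz homeomorphic, then $\deg Q=\deg\wt Q$.
\end{lemma}

\begin{proof}
The regular parts are homeomorphic, so the links of $V(Q)$ and $V(\wt Q)$ are homotopy equivalent. Put $u=\deg Q-1$. By \cite{MO}, the reduced Betti number of the first link in degree $b-2$ is
\[
\frac{u}{u+1}\big(u^{b-1}+(-1)^b\big).
\]
This is strictly increasing for $u\ge1$.
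\end{proof}

\begin{lemma}\label{lem:notproduct}
Suppose that $\theta>0$, and let $f_*$ be as in Lemma \ref{lem:alg}. If $\wt Q$ is a non-singular form of degree $e$ on $\C^b$, then $V(f_*)$ is not bi-Lipschitz homeomorphic to $\C^{n-b}\times V(\wt Q)$.
\end{lemma}

\begin{proof}
Suppose that it is. If $b=1$, then the cone $V(f_*)$ is smooth, so $f_*$ is the $(e+1)$-th power of a linear form. This is impossible, because $f_*$ has degree exactly one in some $x_i$, $i\in I$.

Let $b\ge2$. At a critical point of $f_*$ all the $Q_i(y)$ vanish, so $y=0$. Thus the critical set has codimension at least two, and $f_*$ is reduced. Having no common zero other than $0$, the $Q_i$ span a space of dimension at least two. The discriminant of forms of degree $e$ is homogeneous of positive degree, so it vanishes at some non-zero element $Q=\sum_{i\in I}c_iQ_i$ of this space.

Let $c\in\C^n$ have the coordinates $c_i$ for $i\in I$, and $0$ otherwise. Then
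\[
f_*(c+x)=Q(y)+f_*(x).
\]
So $c$ is a singular point of $V(f_*)$, with tangent cone $\C^{n-b}\times V(Q)$. Its image is a singular point of $\C^{n-b}\times V(\wt Q)$, where the tangent cone is $\C^{n-b}\times V(\wt Q)$ itself. These two cones are therefore bi-Lipschitz homeomorphic.

Comparing their singular loci, we see that the singular locus of the reduced cone $V(Q)$ is exactly $\{0\}$. Its reduced equation is thus a non-singular form of degree at least $2$. By Lemma \ref{lem:cones}, this degree is $e$. So $Q$ itself is non-singular, contrary to its choice.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Proposition \ref{prop:weights}, $w=\wt w$ and Hypothesis $\mathrm A_k$ holds with $k=n-b$. Let $a\in U_k$ and $\wt a\in\wt U_k$ consist of the first $k$ coordinates of $\mathbf p$ and $\wt{\mathbf p}$. The forms $H_a$ and $\wt H_{\wt a}$ are non-singular, of degrees $e$ and $\wt e$.

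We blow up along $p_\nu$ at the scales $r_\nu^\beta$, $0<\beta<w_n$. Up to the factor $1/\alpha!$, the coefficient of $x^\alpha$ in $f(p_\nu+r_\nu^\beta x)$ is
\[
r_\nu^{\beta|\alpha|}\,\partial^\alpha f(p_\nu)
=r_\nu^{\,d-\langle w,\alpha\rangle+\beta|\alpha|}\big(\partial^\alpha F(\mathbf p)+o(1)\big)
=r_\nu^{\beta|\alpha|}\big(\partial^\alpha f(0)+o(1)\big).
\]
We use the last expression for $|\alpha|\ge e+1$ and the middle one for $|\alpha|\le e$. For $|\alpha|\le e$,
\[
d-\langle w,\alpha\rangle+\beta|\alpha|\ \ge\ d-(w_n-\beta)|\alpha|\ \ge\ \theta+\beta e,
\]
with equality throughout exactly when $x^\alpha$ is a monomial of degree $e$ in $y$. Since $F$ has degree at most $e$ in $y$, we obtain
\begin{align}
r_\nu^{-\theta-\beta e}f(p_\nu+r_\nu^\beta x)&\longrightarrow H_a(y)&&\text{if }\theta<\beta<w_n,\label{eq:lim1}\\
r_\nu^{-\beta(e+1)}f(p_\nu+r_\nu^\beta x)&\longrightarrow f_*(x)&&\text{if }0<\beta<\theta.\label{eq:lim2}
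\end{align}
The corresponding limits hold for $g$ along $\varphi(p_\nu)$. We first show that $e=\wt e$.

\smallskip
\noindent\textbf{Case $b\ge2$.} Take $\max\{\theta,\wt\theta\}<\beta<w_n$. By \eqref{eq:lim1} and Lemma \ref{lem:limit}, the sets $\C^k\times V(H_a)$ and $\C^k\times V(\wt H_{\wt a})$ are bi-Lipschitz homeomorphic. Lemma \ref{lem:cones} gives $e=\wt e$.

\smallskip
\noindent\textbf{Case $b=1$.} At the scale $r_\nu^{w_n}$ the limit is the height function itself:
\[
r_\nu^{-d}f(p_\nu+r_\nu^{w_n}x)\longrightarrow F_a(\mathbf p_n+x_n).
\]
Since $a\in U_k$, the polynomial $F_a$ has degree $e$ and simple roots. So the zero set of the limit has $e$ connected components. The same applies to $g$, and Lemma \ref{lem:limit} gives $e=\wt e$.

\smallskip
Finally, suppose that $\theta\ne\wt\theta$, say $\wt\theta<\theta$. Take $\wt\theta<\beta<\theta$, and apply \eqref{eq:lim2} to $f$ and \eqref{eq:lim1} to $g$. By Lemma \ref{lem:limit}, $V(f_*)$ is bi-Lipschitz homeomorphic to $\C^k\times V(\wt H_{\wt a})$. This contradicts Lemma \ref{lem:notproduct}. Hence $\theta=\wt\theta$ and $d=\wt d$.
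\end{proof}

\section{Bi-Lipschitz equivalence vs. embedded topology}

Theorem \ref{thm:main} applies in particular to function-germs which are bi-Lipschitz right, right-left or contact equivalent, since each of these relations gives a bi-Lipschitz homeomorphism of the zero sets. It also shows that several invariants of the embedding depend only on the metric space.

\begin{corollary}\label{cor:inv}
Let $f,g\colon(\C^n,0)\to(\C,0)$ be semi-quasihomogeneous germs whose zero sets are bi-Lipschitz homeomorphic as germs at $0$. Then:
\begin{enumerate}
\item $V(f)$ and $V(g)$ have the same multiplicity;
\item $f$ and $g$ have the same Milnor number and the same spectrum;
\item $f$ and $g$ are topologically right equivalent. In particular, $V(f)$ and $V(g)$ have the same embedded topological type.
\end{enumerate}
\end{corollary}

\begin{proof}
The germs have the same type $(w;d)$, so (1) follows from Lemma \ref{lem:alg}(3). With the convention that they lie in $(0,n)$, the spectral numbers of a semi-quasihomogeneous germ of this type are the exponents, counted with multiplicity, of
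\[
\prod_{i=1}^n\frac{t^{w_i/d}-t}{1-t^{w_i/d}},
\]
and the Milnor number is $\prod(d/w_i-1)$ (see \cite{AGV,MO}). This gives (2).

For (3) we use Kuo's vector field \cite{K} in its weighted form. The principal parts of type $(w;d)$ form a Zariski open, hence connected, subset of a complex vector space. So $f$ and $g$ are joined by a smooth path $h_\tau$, $\tau\in[0,1]$, of semi-quasihomogeneous polynomials of this type and of bounded degree. Near $0$, inequality \eqref{eq:basic} with $r=1$ holds uniformly in $\tau$, and $|\partial_\tau h_\tau|\lesssim\rho^d$. The time-dependent vector field with components
\[
v_j=-\partial_\tau h_\tau\,\frac{\rho^{2w_j}\,\overline{\partial_jh_\tau}}{\sum_l\rho^{2w_l}|\partial_lh_\tau|^2}
\]
is locally Lipschitz off the origin and satisfies $|v_j|\lesssim\rho^{w_j}$. Its flow changes $\rho$ by a bounded factor, so it extends to homeomorphism-germs fixing $0$. The value of $h_\tau$ is constant along the trajectories, which proves (3).
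\end{proof}

\noindent\textbf{A final remark on the hypotheses.} Theorem \ref{thm:main} as stated does not hold for the inner metric, since all irreducible plane curves are inner bi-Lipschitz homeomorphic. We do not address the inner metric for $n\ge3$. Corollary \ref{cor:inv}(1) fails in higher codimension, even for homogeneous isolated singularities \cite{BFSV}. Lastly, the type is not a complete invariant. The Brian\c con--Speder family
\[
x_1^{15}+x_1x_2^7+x_3^5+t\,x_2^6x_3
\]
has type $(1,2,3;15)$ for small $t$, but its zero sets for $t=0$ and $t\ne0$ are not even inner bi-Lipschitz homeomorphic \cite{BFN2}.

\begin{thebibliography}{99}

\bibitem{AF} A. Andreotti and T. Frankel. \emph{The Lefschetz theorem on hyperplane sections}. Ann. of Math. 69, 713--717, (1959).

\bibitem{AGV} V. I. Arnold, S. M. Gusein-Zade and A. N. Varchenko. \emph{Singularities of differentiable maps}, Vols. I and II. Birkh\"auser, (1985, 1988).

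\bibitem{BFN1} L. Birbrair, A. Fernandes and W. D. Neumann. \emph{Bi-Lipschitz geometry of weighted homogeneous surface singularities}. Math. Ann. 342, 139--144, (2008).

\bibitem{BFN2} L. Birbrair, A. Fernandes and W. D. Neumann. \emph{Separating sets, metric tangent cone and applications for complex algebraic germs}. Selecta Math. 16, 377--391, (2010).

\bibitem{BFSV} L. Birbrair, A. Fernandes, J. E. Sampaio and M. Verbitsky. \emph{Multiplicity of singularities is not a bi-Lipschitz invariant}. Math. Ann. 377, 115--121, (2020).

\bibitem{Bri} E. Brieskorn. \emph{Beispiele zur Differentialtopologie von Singularit\"aten}. Invent. Math. 2, 1--14, (1966).

\bibitem{Br} S. A. Broughton. \emph{Milnor numbers and the topology of polynomial hypersurfaces}. Invent. Math. 92, 217--241, (1988).

\bibitem{CF} L. C\^amara and A. Fernandes. \emph{Bi-Lipschitz versus analytic equivalence of two variable complex quasihomogeneous function-germs}. arXiv preprint, (2025).

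\bibitem{Fe} A. Fernandes. \emph{Fast loops on semi-weighted homogeneous hypersurface singularities}. arXiv:1003.2812, (2010).

\bibitem{FS} A. Fernandes and J. E. Sampaio. \emph{Multiplicity of analytic hypersurface singularities under bi-Lipschitz homeomorphisms}. J. Topol. 9, 927--933, (2016).

\bibitem{Ha} H. A. Hamm. \emph{Zum Homotopietyp Steinscher R\"aume}. J. Reine Angew. Math. 338, 121--135, (1983).

\bibitem{KM} D. Kerner and R. Mendes. \emph{Fast vanishing cycles on perturbations of complex weighted-homogeneous complete intersection germs}. arXiv:2311.13423.

\bibitem{K} T.-C. Kuo. \emph{On $C^0$-sufficiency of jets of potential functions}. Topology 8, 167--171, (1969).

\bibitem{Lo} E. J. N. Looijenga. \emph{Isolated singular points on complete intersections}. London Math. Soc. Lecture Note Ser. 77, Cambridge Univ. Press, (1984).

\bibitem{MO} J. Milnor and P. Orlik. \emph{Isolated singularities defined by weighted homogeneous polynomials}. Topology 9, 385--393, (1970).

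\bibitem{OAI} OpenAI. \emph{Ambiently homeomorphic isolated hypersurfaces of multiplicities two and three}. Preprint, \texttt{github.com/openai/math}, (2026).

\bibitem{Pa} W. Paw\l ucki. \emph{Le th\'eor\`eme de Puiseux pour une application sous-analytique}. Bull. Polish Acad. Sci. Math. 32, 555--560, (1984).

\bibitem{Sae} O. Saeki. \emph{Topological invariance of weights for weighted homogeneous isolated singularities in $\C^3$}. Proc. Amer. Math. Soc. 103, 905--909, (1988).

\bibitem{Sai} K. Saito. \emph{Quasihomogene isolierte Singularit\"aten von Hyperfl\"achen}. Invent. Math. 14, 123--142, (1971).

\bibitem{S1} J. E. Sampaio. \emph{Bi-Lipschitz homeomorphic subanalytic sets have bi-Lipschitz homeomorphic tangent cones}. Selecta Math. 22, 553--559, (2016).

\bibitem{S2} J. E. Sampaio. \emph{The metric Zariski multiplicity conjecture in dimension 4}. arXiv:2610.41954, (2026).

\bibitem{YS} E. Yoshinaga and M. Suzuki. \emph{Topological types of quasihomogeneous singularities in $\C^2$}. Topology 18, 113--116, (1979).

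\end{thebibliography}
\end{document}
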